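# Complexity Classification of Quantum Partition Functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the complexity of computing partition functions of quantum spin systems to high precision. Fix a finite set of local terms, of any locality and local dimension, and a nonzero inverse temperature. If every term is a sum of one-body operators, the problem is solvable in polynomial time. Otherwise it is #P-hard, even when each particle occurs in a bounded number of terms.

## 1. Introduction

Dichotomy theorems identify exactly which models of classical statistical mechanics have efficiently computable partition functions. The same question can be asked in quantum statistical mechanics. There the energy is a Hermitian operator $H$, and the partition function at inverse temperature $\beta$ is $Z=\operatorname{Tr}e^{-\beta H}$.

A model is specified by its local terms. With $X,Y,Z$ denoting the Pauli matrices, the Heisenberg ferromagnet places $-(X\otimes X+Y\otimes Y+Z\otimes Z)$ on the edges of a graph. The XY ferromagnet omits the last summand. The transverse-field Ising model combines $Z\otimes Z$ with $X$. In these examples overlapping terms do not commute, so $e^{-\beta H}$ is not a product of local Boltzmann weights.

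We classify all such models. The terms and the temperature are fixed. The input lists the places where terms are applied, with repetitions allowed, and asks for a prescribed number of bits of the partition function. We prove that every genuine interaction makes this problem #P-hard at every temperature, already at bounded degree.

For classical systems, dichotomies are known for graph homomorphisms [15, 9], for weighted counting constraint satisfaction [10], and recently for Holant problems on every finite domain [23]. They concern sums of products over a fixed finite domain, and do not apply to non-commuting terms. On the quantum side, computing the density of states of unrestricted local Hamiltonians is equivalent to #P [8], and approximating the partition function is studied in [5]. Classifications by interaction type concern the ground energy of two-qubit interactions, with signed weights [13, 7] or positive weights [20, 19].

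Ground energy hardness gives hardness of the partition function when the inverse temperature or the weights grow with the input. It gives nothing for the Heisenberg ferromagnet, whose ground energy is trivial. Moreover, relative error $\epsilon$ can be achieved in time polynomial in $1/\epsilon$ for the XY ferromagnet, by a randomized algorithm [6], and for all bounded-degree models at high temperature [17, 18]. Our theorems show that achieving time polynomial in $\log(1/\epsilon)$ is #P-hard in both situations. To our knowledge, no counting dichotomy for quantum spin systems was known, even for a single two-qubit term.

The proof writes the partition function as a tensor network with infinite-dimensional edges. Long paths are then close to finite rank, but their dominant part carries no information. We cancel that part with the parity construction of Cai, Fürer and Immerman [12], whose use as a filter in counting reductions is due to Curticapean [14]. We also use an idea of Cai, Fu and Xia [11, Section 5]: a degenerate Vandermonde system still determines the subsums over cosets of a lattice of exponents. Our eigenvalues are arbitrary complex numbers, so we prove a numerically stable variant. Most of the remaining work is to show that what survives the cancellation is nonzero for every interaction and every temperature.

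## 2. Preliminaries and notations

Fix a local dimension $d$, a real $\beta\ne0$, and a finite set $\mathcal S$ of Hermitian operators, each acting on some number of qudits $\mathbb C^d$. An *$\mathcal S$-Hamiltonian* $H$ is the sum of a list of terms. Each term is a member of $\mathcal S$ applied to an ordered tuple of distinct qudits, and terms may be repeated. The *degree* of $H$ is the largest number of terms, counted with repetition, that act on one qudit.

The problem $\operatorname{QPF}(\mathcal S,\beta)$ takes $H$ and an integer $b$, with $b$ and the number of qudits in unary. It asks for $\operatorname{Tr}e^{-\beta H}$ with relative error at most $2^{-b}$. Hardness refers to polynomial-time Turing reductions that succeed for all valid oracle answers. An operator is *interacting* if it is not a sum of operators that each act on a single qudit.

**Two-site form.** Let $g\in\mathcal S$ be interacting. Expand it in a tensor product basis built from $I$ and traceless operators. Some basis element with two non-identity factors has a nonzero coefficient. Call one of these two qudits an *A site*, and group all other qudits of $g$ into one *B site*.

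Write $\operatorname{tr}$ for the trace normalized by $\operatorname{tr}I=1$. Choose a Hermitian basis $B_0=I,B_1,\dots,B_D$ of the operators on a B site with $\operatorname{tr}(B_aB_{a'})=\delta_{aa'}$. Then
$$h:=-\beta g=\sum_{a=0}^D A_a\otimes B_a ,$$
where the $A_a$ are Hermitian and some $A_a$ with $a\ge1$ is not a scalar. For a bipartite graph $G$ on A and B sites, with couplings $t_e$, put
$$Z(G)=\operatorname{tr}\exp\Big(\sum_e t_eh_e\Big).$$
For positive integer couplings this is an instance of $\operatorname{QPF}(\mathcal S,\beta)$, up to a power of $d$. Couplings are $1$ unless stated otherwise. We use the standard inequality
$$|\log\operatorname{tr}e^{H}-\log\operatorname{tr}e^{H'}|\le\|H-H'\|\qquad(H,H'\text{ Hermitian}).\tag{1}$$
The letter $C$ denotes constants that do not depend on the input of the reduction.

**Signatures.** We use a space-time representation of the usual kind (see [1]). Let $\Omega$ consist of the finite subsets of $[0,1]$ in which each point carries a label from $\{0,\dots,D\}$. On $n$-point sets, let $\nu$ be Lebesgue measure on $\{s_1<\dots<s_n\}$ times counting measure on the labels. In particular $\nu(\{\emptyset\})=1$.

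A *gadget* consists of finitely many sites, an operator $H$ on them called its Hamiltonian, and dangling edges called *legs*. Assign $\omega_i\in\Omega$ to leg $i$, and list the points of all the $\omega_i$ as $s_1\le\dots\le s_n$. If the $j$th point has label $a$, let $X_j$ be $A_a$ or $B_a$, acting on the site of its leg. The *signature* of the gadget is
$$\sigma(\omega_1,\dots,\omega_p)=\operatorname{tr}\big(e^{s_1H}X_1e^{(s_2-s_1)H}X_2\cdots X_ne^{(1-s_n)H}\big).$$
It satisfies
$$|\sigma|\le e^{\|H+H^\dagger\|/2}\,C^{|\omega_1|+\dots+|\omega_p|},\tag{2}$$
so it lies in $L^2(\nu^p)$. For $f_i\in L^2(\nu)$ we write $\sigma(f_1,\dots,f_p)=\int\sigma\prod_if_i\,d\nu^p$. All pairings and transposes are bilinear, without complex conjugation.

**Lemma 2.1.** *Join pairs of legs of distinct gadgets, each pair consisting of a leg at an A site and a leg at a B site. For each new edge $e$, add $t_eh_e$ to the sum of the Hamiltonians. The resulting signature is obtained by giving the two legs of each $e$ the same argument $\omega_e$, multiplying the signatures, and integrating against $\prod_et_e^{|\omega_e|}d\nu(\omega_e)$.*

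*Proof.* Let $V=\sum_et_eh_e$. Expand each exponential in the new signature by the Dyson series
$$e^{s(H+V)}=\sum_{n\ge0}\int_{0<s_1<\dots<s_n<s}e^{s_1H}Ve^{(s_2-s_1)H}\cdots Ve^{(s-s_n)H}\,ds_1\cdots ds_n .$$
Substitute $h=\sum_aA_a\otimes B_a$. The trace factors over the gadgets, and (2) gives absolute convergence. ∎

By Cauchy–Schwarz, such a network of $L^2$ functions with unit couplings is bounded by the product of their norms.

**Lemma 2.2.** *Consider gadgets with Hamiltonians of the form $H_0+\sum_it_iH_i$, with all $H_i$ Hermitian. Let $F(t_1,t_2,\dots)$ be a polynomial in values of their signatures on fixed $L^2$ functions. If $F$ vanishes whenever all $t_i$ are positive integers, then $F$ vanishes identically.*

*Proof.* By (2), $F$ is entire and $|F|\le C\exp(C\sum_i|\operatorname{Re}t_i|)$. Carlson's theorem [3, Chapter 9] says that an entire function of exponential type is zero if it is bounded on the imaginary axis and vanishes at the positive integers. Apply it to one variable at a time. ∎

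We also need the absence of phase transitions in one dimension.

**Theorem 2.3** ([2]; see [4, Theorem 6.2.47 and Proposition 5.3.25]). *A two-sided infinite spin chain with uniformly bounded nearest-neighbor terms, not necessarily translation invariant, has a unique KMS state at each temperature. The Gibbs states of intervals increasing to the whole chain converge to it on local observables. This remains true if the two ends of each interval are joined by a uniformly bounded term.*

## 3. Main theorem

**Theorem 3.1.** *If $\mathcal S$ contains an interacting operator, then there is a constant $\Delta=\Delta(\mathcal S,\beta)$ such that $\operatorname{QPF}(\mathcal S,\beta)$ is #P-hard on Hamiltonians of degree at most $\Delta$. Otherwise $\operatorname{QPF}(\mathcal S,\beta)$ is solvable in polynomial time.*

The algorithm assumes that $\beta$ and the entries of $\mathcal S$ are polynomial-time computable, for example algebraic. The hardness statement needs no such assumption. Hardness also occurs inside the range of the high-temperature algorithms.

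**Theorem 3.2.** *For every interacting $g$ and every $\epsilon>0$, there are a rational $\beta>0$ and an integer $\Delta$ with $\beta\Delta<\epsilon$ such that $\operatorname{QPF}(\{g\},\beta)$ is #P-hard at degree at most $\Delta$.*

We do not optimize $\Delta$. Our instances repeat terms and need not be planar. We make no claim about variants that forbid repetition, require planarity, or force an additional field on every qudit.

The tractable case is immediate. If no term is interacting, then $H=\sum_vH_v$ with $H_v$ acting on qudit $v$, and the partition function is $\prod_v\operatorname{Tr}e^{-\beta H_v}$. We prove hardness in five steps.

1. A long path has a dominant part of rank one, followed by a nonzero part of finite rank $r$.
2. A star transmits these $r$ modes, and a strong field at its center blocks them.
3. Coupling stars produces a sum of squares, which lies in the span of the cumulants of gadgets with integer couplings.
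4. Varying the lengths of paths can stand in for taking linear combinations.
5. The difference between two partition functions isolates a network of cumulants, multiplied by the answer to a #P-hard problem.

## 4. Step 1: Long paths

Let $Q$ be the signature of a single A site with two legs and Hamiltonian $0$. Let $P$ be the same for a B site. Both are symmetric Hilbert–Schmidt kernels. So $T=QP$, a form of the quantum transfer matrix [21], is trace class. Let $\mathsf C_{2n}$ be the cycle on $2n$ sites, where $\mathsf C_2$ is a double edge. By Lemma 2.1 and Lidskii's theorem,
$$Z(\mathsf C_{2n})=\operatorname{Tr}T^n=\sum_i\lambda_i^n,\tag{3}$$
where the eigenvalues are listed with algebraic multiplicity.

**Lemma 4.1.** *There is a positive integer $w$ such that, after $h$ is replaced by $wh$, the operator $T$ has at least two nonzero eigenvalues, counted with multiplicity.*

*Proof.* Give every edge coupling $t$ and let $F(t)=Z(\mathsf C_2)^2-Z(\mathsf C_4)$. By (3), it suffices to find $w$ with $F(w)\ne0$.

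Write $h$ as the sum of a constant, two traceless one-body terms, and an operator $h'\neq0$ whose two partial traces vanish. The Hamiltonians of $\mathsf C_2\sqcup\mathsf C_2$ and $\mathsf C_4$ have the same constant and one-body parts. At $t=1$, the squares of their two-body parts have normalized traces $8\operatorname{tr}h'^2$ and $4\operatorname{tr}h'^2$. Hence $F''(0)=4\operatorname{tr}h'^2>0$, and Lemma 2.2 gives $w$. ∎

We make this replacement from now on.

**Lemma 4.2.** *The operator $T$ has a simple eigenvalue $\lambda>0$ that exceeds all other eigenvalues in modulus.*

*Proof.* Let $\mathsf P_{2n}$ be the path on $2n$ sites. Give coupling $t\in[0,1]$ to one edge of $\mathsf C_{2n}$, or to the middle edge of $\mathsf P_{4n}$. In both cases $\frac d{dt}\log Z$ is the Gibbs expectation of $h$ on that edge. By Theorem 2.3, the two expectations have the same limit as $n\to\infty$. Integrating over $t$, we find that
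$$Z(\mathsf C_{2n})/Z(\mathsf P_{2n})\quad\text{and}\quad Z(\mathsf P_{4n})/Z(\mathsf P_{2n})^2$$
have the same positive limit. Therefore $Z(\mathsf C_{4n})/Z(\mathsf C_{2n})^2\to1$.

Let $\lambda$ be the spectral radius, and let $\mu$ be the number of eigenvalues of modulus $\lambda$. Along some sequence $n\to\infty$, all of them satisfy $(\lambda_i/\lambda)^n\to1$. By (3), the ratio tends to $\mu/\mu^2$ along this sequence, so $\mu=1$. This eigenvalue is positive because (3) is positive for every $n$. ∎

Let $\rho\lambda$ be the next largest modulus of an eigenvalue, so $0<\rho<1$. Let $r\geq1$ be the total multiplicity of the eigenvalues of that modulus. A *link of length $\ell$* is a path on $2\ell+1$ sites whose ends are A sites, with a leg at each end. Its signature is $T^\ell Q$.

**Lemma 4.3.** *There are $\varphi,\psi_1,\dots,\psi_r\in L^2(\nu)$, a number $0<\theta<\rho$, and a symmetric $r\times r$ matrix $\Lambda$ whose eigenvalues all have modulus $\rho$, such that in $L^2(\nu^2)$*
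$$T^\ell Q=\lambda^\ell(\varphi\otimes\varphi+E_\ell),\qquad E_\ell=\sum_{i,j}(\Lambda^\ell)_{ij}\,\psi_i\otimes\psi_j+O(\theta^\ell).\tag{4}$$
*In the basis $\varphi,\psi_1,\dots,\psi_r$, both the operator $T$ and the bilinear form $P$ have matrix $\operatorname{diag}(\lambda,\lambda\Lambda)$.*

*Proof.* Let $\Pi_0,\Pi_1$ be the Riesz projections of $T$ for the eigenvalues of modulus $\lambda$ and $\rho\lambda$. The identity $(\zeta-QP)^{-1}Q=Q(\zeta-PQ)^{-1}$ shows that $\Pi_jQ$ is symmetric. It has the same range as $\Pi_j$, because $\Pi_jQP=\Pi_jT$ does. Diagonalizing these nondegenerate symmetric tensors over $\mathbb C$ gives bases of the two ranges with
$$\Pi_0Q=\varphi\otimes\varphi,\qquad \Pi_1Q=\sum_i\psi_i\otimes\psi_i.\tag{5}$$
Multiply on the right by $P$ and apply the results to the basis vectors. This gives $P(\varphi,\varphi)=\lambda$, $P(\varphi,\psi_j)=0$ and $T\psi_j=\sum_iP(\psi_i,\psi_j)\psi_i$. Put $\Lambda_{ij}=P(\psi_i,\psi_j)/\lambda$. Now (4) follows, since $T(1-\Pi_0-\Pi_1)$ has spectral radius less than $\rho\lambda$. ∎

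**Lemma 4.4.** *If a gadget has a Hermitian Hamiltonian and all its legs are at B sites, then $\sigma(\varphi,\dots,\varphi)\ne0$.*

*Proof.* Suppose there are $p$ legs. Join two copies of the gadget by $p$ links of length $\ell$. By (4), the partition function is $\lambda^{p\ell}(\sigma(\varphi,\dots,\varphi)^2+o(1))$. A change of bounded norm in the Hamiltonian turns this system into $p$ copies of $\mathsf C_{2\ell}$ and some isolated sites. By (1) and (3), the partition function is at least a positive constant times $\lambda^{p\ell}$. ∎

For $x\in\mathbb C^r$, write $\varphi_x=\varphi+\sum_ix_i\psi_i$.

## 5. Step 2: Stars

A *star* has a central A site joined with coupling $t$ to $2q$ B sites, called *arms*. Each arm has one leg. For the analysis only, we add a field $\sum_a\xi_aA_a$ at the center, with $\xi\in\mathbb R^{D+1}$. Put
$$z(x,y;\xi)=\sigma(\varphi_x,\varphi_y,\varphi,\dots,\varphi),\qquad M(\xi)_{ij}=\partial_{x_i}\partial_{y_j}\log z\,\big|_{x=y=0}.$$
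By Lemma 4.4, the symmetric matrix $M(\xi)$ is defined and real-analytic on all of $\mathbb R^{D+1}$.

**Lemma 5.1.** *For every sufficiently large $q$, there is a positive integer $t$ for which $M(0)$ is invertible.*

*Proof.* Let $c=(P\varphi)(\emptyset)$. This is the value at $\varphi$ of a single B site with one leg, so $c\ne0$. For a star with $j+2$ arms and no field, let $N_j(t)$ be the matrix with entries $\sigma(f,f',\varphi,\dots,\varphi)/c^j$, for $f,f'\in\{\varphi,\psi_1,\dots,\psi_r\}$. Taking a Schur complement shows that $M(0)$ is invertible exactly when $N_{2q-2}(t)$ is.

Let $\sigma_A$ be the signature of an A site with $j+2$ legs and Hamiltonian $0$. By Lemma 2.1, the entries of $N_j(t)$ are
$$\int t^{\sum_i|\omega_i|}\,\sigma_A(\omega_1,\dots,\omega_{j+2})\,(Pf)(\omega_1)\,(Pf')(\omega_2)\prod_{i\ge3}\frac{(P\varphi)(\omega_i)}c\;d\nu^{j+2}.$$
An empty $\omega_i$ with $i\geq3$ has no effect on the integrand. Classify the terms by the number $l$ of nonempty ones. The coefficient of $t^n$ then has the form $\sum_{l\le n}c_{n,l}\binom jl$, with $c_{n,l}$ independent of $j$. So every Taylor coefficient of $\det N_j(t)$ is a polynomial in $j$.

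For $j=0$ and $t=1$ the signature is $PQP$. By Lemma 4.3, $N_0(1)=\operatorname{diag}(\lambda^2,\lambda^2\Lambda^2)$, which is invertible. Thus one of these polynomials is nonzero, and $\det N_j\not\equiv0$ for all large $j$. Now apply Lemma 2.2. ∎

Fix such $q$ and $t$, with $q\ge2048\,r^4$.

**Lemma 5.2.** *There is $\xi^*\in\mathbb R^{D+1}$ with $\xi^*_0=0$ such that $M(s\xi^*)\to0$ as $s\to+\infty$.*

*Proof.* Choose $F=\sum_{a\ge1}\xi^*_aA_a$ so that its largest eigenvalue $\mu$ has the smallest possible multiplicity. Let $\Pi$ be the projection on that eigenspace. For each $a\ge1$ we have $\Pi A_a\Pi=\alpha_a\Pi$ with $\alpha_a$ real. Otherwise, first-order perturbation theory would give $F+\epsilon A_a$ a largest eigenvalue of smaller multiplicity, for small $\epsilon>0$.

Since $B_0=I$, we may move the terms $A_0\otimes B_0$ of the $2q$ edges into the Hamiltonian of the center, which becomes $sF+2qtA_0$. Apply Lemma 2.1 to the remaining parts of these edges, so that only labels $a\ge1$ occur. For fixed $v>0$, perturbation theory gives
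$$e^{v(sF+2qtA_0-s\mu)}\longrightarrow\Pi\, e^{2vqt\,\Pi A_0\Pi}\,\Pi ,$$
and the left side has norm at most $e^{2vqt\|A_0\|}$. Hence $e^{-s\mu}$ times the signature of the center converges almost everywhere to $c'\prod\alpha_a$, with one factor for each point and with $c'>0$. By dominated convergence,
$$e^{-s\mu}z(x,y;s\xi^*)\longrightarrow c'\,\sigma_B(\varphi_x)\,\sigma_B(\varphi_y)\,\sigma_B(\varphi)^{2q-2}.$$
Here $\sigma_B$ is the signature of a B site with one leg and Hamiltonian $t\sum_{a\ge1}\alpha_aB_a$. By Lemma 4.4, $\sigma_B(\varphi)\ne0$. The limit is a function of $x$ times a function of $y$, so its mixed logarithmic derivatives vanish. ∎

For $p\ge1$, let $I_p=\{0,\dots,D\}^p\setminus\{(0,\dots,0)\}$. For $\mathbf a\in I_p$, put $M_{\mathbf a}=\partial_{\xi_{a_1}}\cdots\partial_{\xi_{a_p}}M(0)$.

**Lemma 5.3.** *There are positive integers $u,p_1,\dots,p_{4u}$ for which the array*
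$$R(\mathbf a_1,\dots,\mathbf a_{4u})=\operatorname{Tr}(M_{\mathbf a_1}\cdots M_{\mathbf a_{4u}}),\qquad\mathbf a_j\in I_{p_j},$$
*is real and not identically zero.*

*Proof.* Since $M(0)^4$ is not nilpotent, $\operatorname{Tr}M(0)^{4u}\ne0$ for some $u\geq1$. Consider the real-analytic function
$$(s_1,\dots,s_{4u})\longmapsto\operatorname{Tr}\prod_{j=1}^{4u}\big(M(s_j\xi^*)-M(0)\big).$$
By Lemma 5.2, it tends to $\operatorname{Tr}M(0)^{4u}$ when all $s_j\to\infty$. So it has a nonzero Taylor coefficient at the origin. The corresponding exponents $p_j$ are positive, because the function vanishes whenever some $s_j=0$. This coefficient is a linear combination of entries of $R$, so $R\neq0$.

For reality, let $f^*(\omega)=\overline{f(\omega^{\mathrm{rev}})}$, where $\omega^{\mathrm{rev}}$ replaces each time $s$ by $1-s$. Taking adjoints in the definition of a signature gives $\overline{\sigma(f_1,\dots,f_p)}=\sigma(f_1^*,\dots,f_p^*)$ when the Hamiltonian is Hermitian. Thus $P$ and $Q$ commute with $*$. So do $\Pi_0$ and $\Pi_1$, since they are defined by moduli of eigenvalues.

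By (5), $\varphi^*=\pm\varphi$ and $\psi_i^*=\sum_jU_{ij}\psi_j$ with $U^{\mathsf T}U=I$. It follows that $\overline{M(\xi)}=UM(\xi)U^{-1}$ for all real $\xi$. The same relation holds for every $M_{\mathbf a}$, so $R$ is real. ∎

## 6. Step 3: Junctions

A *junction* $\Gamma$ is a graph with positive integer couplings and with legs at B sites, together with four disjoint sets of $q$ legs, called *ports*. Its signature must be invariant under permutations within each port. It may have further legs.

Put $\varphi_{x_j}$ on one leg of port $j$, for $j=1,\dots,4$, and put $\varphi$ on all other legs. Divide by $\sigma(\varphi,\dots,\varphi)$. The result $z_\Gamma(x_1,x_2,x_3,x_4)$ is affine in each $x_j$ and has constant term $1$. The *cumulant* of $\Gamma$ is the four-linear form
$$\kappa(\Gamma)=\partial_{x_1}\partial_{x_2}\partial_{x_3}\partial_{x_4}\log z_\Gamma\,\big|_{0}\in(\mathbb C^r)^{\otimes4}.$$
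Let $\mathcal L$ be the complex span of the cumulants of all junctions.

**Lemma 6.1.** *For every $p\ge1$, the tensor $J_p=\sum_{\mathbf a\in I_p}M_{\mathbf a}\otimes M_{\mathbf a}$ belongs to $\mathcal L$.*

*Proof.* We use the replica method for isolating connected terms. Take two groups of $n$ and $n'$ stars, without fields. Add $p$ new B sites, called *mediators*. Join mediator $i$ to every center of the first group with coupling $s_i$, and to every center of the second group with coupling $s_i'$.

Split the legs of each star into a left half and a right half. In every star of the first group, put $\varphi_x$ on one left leg and $\varphi_y$ on one right leg. Do the same with $x',y'$ in the second group, and put $\varphi$ on all other legs. Call the resulting value $\mathcal Z$, and let
$$\Phi=\partial_x\partial_y\partial_{x'}\partial_{y'}\log\mathcal Z\,\big|_{x=y=x'=y'=0}.$$

For positive integers $s_i,s_i'$, the chain rule writes $\Phi$ as a sum of cumulants of junctions whose ports are half-stars. So $\Phi\in\mathcal L$. Apply a linear functional that annihilates $\mathcal L$, clear the denominator $\mathcal Z(0)^4$, and use Lemma 2.2. This shows that $\Phi\in\mathcal L$ for all $s_i,s_i'$ near $0$. In particular, its Taylor coefficient of $\prod_is_is_i'$ lies in $\mathcal L$.

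We compute this coefficient by Lemma 2.1, working modulo all $s_i^2$ and $s_i'^2$. Each mediator then receives at most one point from each group. Its signature is $1$, $\operatorname{tr}B_a=\delta_{a0}$, or $\operatorname{tr}B_aB_{a'}=\delta_{aa'}$, whatever the times of the points. By the Dyson series, inserting $A_a$ at a center of the first group, summed over centers and integrated over time, acts as $\partial_a=\partial/\partial\xi_a$ on $z(x,y;\xi)^n$. Similarly, the second group gives $\partial'_a=\partial/\partial\xi'_a$.

Write $f=\log z(x,y;\xi)$ and $f'=\log z(x',y';\xi')$, defined near the origin. We obtain $\mathcal Z\equiv\mathcal D[e^{nf+n'f'}]$, where
$$\mathcal D[F]=\prod_{i=1}^p\Big(1+s_i\partial_0+s_i'\partial_0'+s_is_i'\sum_{a=0}^D\partial_a\partial_a'\Big)F\;\Big|_{\xi=\xi'=0}.$$
The coefficient of $\prod_is_is_i'$ in $\log\mathcal D[e^{nf+n'f'}]$ is a polynomial in $n$ and $n'$. Since $\mathcal D[1]=1$,
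$$\partial_n\partial_{n'}\log\mathcal D[e^{nf+n'f'}]\,\big|_{n=n'=0}=\mathcal D[ff']-\mathcal D[f]\,\mathcal D[f'].$$
On the right, the coefficient of $\prod_is_is_i'$ is
$$\sum_{\mathbf a\in\{0,\dots,D\}^p}\partial_{\mathbf a}f\,\partial'_{\mathbf a}f'-\partial_0^pf\,(\partial_0')^pf'=\sum_{\mathbf a\in I_p}\partial_{\mathbf a}f\,\partial'_{\mathbf a}f'.$$
Differentiating in $x,y,x',y'$ gives $J_p$. Thus $J_p$ is the coefficient of $nn'$ in a polynomial whose values at all positive integers $n,n'$ lie in $\mathcal L$. Hence $J_p\in\mathcal L$. ∎

## 7. Step 4: Interpolation

Products of eigenvalues of $\Lambda$ may coincide or be extremely close, so we do not separate them all. We separate only the cosets of the lattice of exponent vectors with coordinate sum zero. Distinct cosets give products of distinct moduli.

**Lemma 7.1.** *Fix $c_1,\dots,c_l\in\mathbb C$. There are integers $N_1,N_2$, given by fixed polynomials in $N$, with the following property. If $W$ is a homogeneous polynomial of degree $N\ge1$ in the entries of $l$ matrices of size $r\times r$, then for every integer $k\ge2$,*
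$$\max_{k\le k_1,\dots,k_l<k+N_1}|W(\Lambda^{k_1},\dots,\Lambda^{k_l})|\ \ge\ \rho^{kN}k^{-N_2}\,|W(c_1I,\dots,c_lI)|.$$

*Proof.* For $0\le\delta\le N$, let $p_\delta(\zeta)=\prod_\mu(\zeta-\mu)^{rN}$. Here $\mu$ ranges over the distinct products of $\delta$ eigenvalues of $\Lambda$, with repetition allowed. The product $p=\prod_\delta p_\delta$ has degree at most $N_1=rN(N+1)^{r+1}$. Let $F$ be a homogeneous polynomial of degree $\delta$ in one matrix. By the Jordan form, the sequence $F(\Lambda^j)$, $j\geq0$, satisfies the linear recurrence with characteristic polynomial $p_\delta$.

The roots of $p_\delta$ have modulus $\rho^\delta$, so the $p_\delta$ are pairwise coprime. Let $e_\delta(\zeta)=\sum_je_{\delta,j}\zeta^j$ be the polynomial of degree less than $\deg p$ such that $\zeta^ke_\delta$ is $1$ modulo $p_\delta$ and $0$ modulo every other $p_{\delta'}$. For homogeneous $F$ of degree at most $N$,
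$$\sum_je_{\delta,j}F(\Lambda^{k+j})=\begin{cases}F(I)&\text{if }\deg F=\delta,\\0&\text{otherwise.}\end{cases}\tag{6}$$

Put $\epsilon=(1-\rho)/2$. Hermite's formula gives
$$e_\delta(z)=\frac1{2\pi i}\oint\zeta^{-k}\,\frac{p(\zeta)-p(z)}{(\zeta-z)\,p(\zeta)}\,d\zeta,$$
over the boundary of the annulus with radii $\rho^\delta(1\pm\epsilon/k)$. On this contour, $|\zeta|\le2$ and $|\zeta^{-k}|\le2\rho^{-\delta k}$. Every root of $p$ lies in the closed unit disk and is at distance at least $\rho^N\epsilon/k$ from the contour. Hence
$$\sum_j|e_{\delta,j}|\le\rho^{-\delta k}(Ck\rho^{-N})^{N_1}.$$

Split $W$ into components $W_{\delta_1,\dots,\delta_l}$ that are homogeneous in each matrix, with $\sum_i\delta_i=N$. Apply (6) in each variable. This bounds $|W_{\delta_1,\dots,\delta_l}(I,\dots,I)|$ by $\rho^{-kN}(Ck\rho^{-N})^{lN_1}$ times the maximum in the statement. Multiply by $\prod_i|c_i|^{\delta_i}$ and sum over the at most $(N+1)^l$ components. Since $k\ge2$, all factors other than $\rho^{-kN}$ are absorbed in $k^{N_2}$. ∎

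## 8. Step 5: The reduction

**The hard problem.** Let $L\ge2$ and consider the torus grid $\mathbb Z_{2L}^2$. Color the horizontal edges between columns $i$ and $i+1$ with $1$ or $2$, according to the parity of $i$. Color the vertical edges with $3$ or $4$ in the same way.

An instance $Y$ assigns to each vertex $w$ a relation $Y_w\subseteq\{0,1\}^4$ on its four edges, ordered by color. Let $\#Y$ be the number of 0-1 edge assignments that satisfy all relations. Computing $\#Y$ is #P-hard. Indeed, a Boolean circuit can be drawn in a grid of polynomial size, with relations for inputs, wires, crossings, fan-outs, gates and an accepting output, and with unused edges forced to $0$. This reduces #SAT [22] to it. Let $Y^0$ be the instance in which every relation is $\{0000\}$, so that $\#Y^0=1$.

**The base graph.** Take $u$ and $p_1,\dots,p_{4u}$ from Lemma 5.3. The multigraph $\Theta$ has a vertex $v=(f,j)$ for each torus edge $f$ and each $1\le j\le u$. If $f$ has color $c$, put $p(v)=p_{(c-1)u+j}$.

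For each torus vertex $w$, add a cycle, the *ring* of $w$, through the $4u$ vertices $(f,j)$ with $f$ incident to $w$, in lexicographic order of $(c,j)$. The graph $\Theta$ is connected, loopless and 4-regular. It has $n=8L^2u$ vertices and $m=2n$ edges. At each vertex, number the four edge ends so that ends $1,2$ lie on one ring and ends $3,4$ on the other.

**Lemma 8.1.** *Put $J_{p(v)}$ at each vertex of $\Theta$, and contract the edges with the standard bilinear form on $\mathbb C^r$. The resulting value $W_*$ is real and satisfies $W_*\ge C^{-m}$.*

*Proof.* Expand each $J_{p(v)}$ and contract each ring. Group the arguments of $R$ into four blocks of $u$. Then $W_*$ is the value of the torus network with the real array $R(a,b,c,d)$ at every vertex, where $a,b,c,d$ index the edges of colors $1,2,3,4$.

We use a reflection argument, as in chessboard estimates [16]. Let $K$ be the real matrix obtained by contracting one row, indexed by its edges of colors $3$ and $4$. Then $W_*=\operatorname{Tr}(KK^{\mathsf T})^L$, which is at least the $2L$th power of any entry of $K$.

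Fix a nonzero entry $R(a,b,c,d)$, and let $R_{cd}$ be the matrix $R(\cdot,\cdot,c,d)$. The entry of $K$ with constant indices $c$ and $d$ is $\operatorname{Tr}(R_{cd}R_{cd}^{\mathsf T})^L\ge R(a,b,c,d)^{2L}$. So $W_*\ge R(a,b,c,d)^{4L^2}$. ∎

Choose junctions $\Gamma_i$ whose cumulants $\kappa_i$ form a basis of $\mathcal L$. There are at most $r^4$ of them. By Lemma 6.1, for each $p\in\{p_1,\dots,p_{4u}\}$ we can write $J_p=\sum_ic_{p,i}^4\kappa_i$ with $c_{p,i}\in\mathbb C$.

Take an $r\times r$ matrix $X_\gamma$ for each of the constantly many pairs $\gamma=(p,i)$. Let $W((X_\gamma))$ be the value of the network on $\Theta$ whose tensor at $v$ is
$$(x_1,\dots,x_4)\longmapsto\sum_i\kappa_i(X_{p(v),i}\,x_1,\dots,X_{p(v),i}\,x_4).$$
Then $W$ is homogeneous of degree $2m$, and $W((c_\gamma I))=W_*$. For an integer vector $\mathbf k=(k_\gamma)$, write $W(\mathbf k)=W((\Lambda^{k_\gamma}))$. Lemmas 7.1 and 8.1 give $N_1,N_3$, polynomial in $m$, such that for all $k\ge2$,
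$$\max_{k\le k_\gamma<k+N_1}|W(\mathbf k)|\ge\rho^{2km}k^{-N_3}.\tag{7}$$
From now on $k\ge N_1$, and $\mathbf k$ lies in this range.

**The oracle instances.** Label the edges of $\Theta$ with elements of $\{0,1\}^4$. Let $v=(f,j)$, where $f=ww'$ has color $c$ and ends $1,2$ lie on the ring of $w$. Call a tuple $\alpha=(\alpha_1,\dots,\alpha_4)$ of labels *allowed at $v$* if

- $\alpha_1=\alpha_2\in Y_w$ and $\alpha_3=\alpha_4\in Y_{w'}$, and
- $\alpha_1$ and $\alpha_3$ agree in coordinate $c$.

Exactly $\#Y$ labelings are allowed at every vertex.

Create a *node* $(v,i,\alpha,\chi)$, which is a copy of $\Gamma_i$, for each vertex $v$, each $i$, each $\alpha$ allowed at $v$, and each $\chi\in\{0,1\}^4$ of even weight. Its *class* is $\gamma=(p(v),i)$. There are at most $r^4\cdot256\cdot8\le q$ nodes at each $v$.

Let $e$ be an edge of $\Theta$ that is end $j$ at $v$ and end $j'$ at $v'$. A *potential link over $e$* is a pair of nodes $(v,i,\alpha,\chi)$ and $(v',i',\alpha',\chi')$ with $\alpha_j=\alpha'_{j'}$. Its *parity* is $\chi_j+\chi'_{j'}\bmod2$. Its length is $k_\gamma+k_{\gamma'}$, where $\gamma,\gamma'$ are the classes of the two nodes.

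For $\tau\in\{0,1\}^{E(\Theta)}$, form $G_\tau$ as follows. For each $e$, install all potential links over $e$ of parity $\tau_e$, using distinct legs of ports $j$ and $j'$. The number of legs used in a port is at most $q$ and does not depend on $\tau$. Attach to every remaining leg a *pendant link* of length $2k$ that ends in a new B site. We regard these sites as nodes with one leg. The couplings and degrees of $G_\tau$ are bounded by constants.

If $e,e'$ are distinct edges at $v$, flip the corresponding two bits of $\chi$ in all nodes at $v$. Since ports are symmetric, this shows that flipping $\tau_e$ and $\tau_{e'}$ does not change $Z(G_\tau)$. As $\Theta$ is connected, $Z(G_\tau)$ depends only on the parity of the weight $|\tau|$. Call the two values $Z_{\rm even}$ and $Z_{\rm odd}$, and put
$$\delta(Y,\mathbf k)=1-Z_{\rm odd}/Z_{\rm even}.$$

**Lemma 8.2.** *Let $\vartheta=\max(\rho,\theta/\rho)<1$. If $k$ is at least a suitable polynomial in $m$, then*
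$$\big|\delta(Y,\mathbf k)-2^{n+1}\,\#Y\cdot W(\mathbf k)\big|\le(Ck^r)^{m+1}\rho^{2km}\vartheta^{2k}.$$

*Proof.* Expand every link by (4). This gives $Z(G_\tau)=\mathcal N\sum_S\operatorname{wt}(S)$, where $S$ ranges over sets of links of $G_\tau$. The links in $S$ carry $E_\ell$, and the others carry $\varphi\otimes\varphi$. The factor $\mathcal N$ is the product of $\lambda^\ell$ over all links and $\sigma(\varphi,\dots,\varphi)$ over all nodes. It is nonzero by Lemma 4.4. Neither $\mathcal N$ nor the weight of a given set $S$ depends on $\tau$, and $\operatorname{wt}(\emptyset)=1$.

All lengths lie in $[2k,4k]$. So $E_\ell$ and its finite-rank part have norm at most $\eta=Ck^r\rho^{2k}$. There are $O(m)$ nodes, potential links and pendant links. Therefore
$$|\operatorname{wt}(S)|\le C^m\eta^{|S|},\qquad Z_{\rm even}/\mathcal N=1+O(C^m\eta).\tag{8}$$

Sum the expansions over all $\tau$ with signs $(-1)^{|\tau|}$. If $S$ has no link over some edge $e$, its contributions cancel in the sum over $\tau_e$. Otherwise $S$ occurs for only one vector $\tau=\tau(S)$. Thus
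$$2^{m-1}(Z_{\rm even}-Z_{\rm odd})/\mathcal N=\sum_S(-1)^{|\tau(S)|}\operatorname{wt}(S),\tag{9}$$
where each $S$ has a link over every edge of $\Theta$.

The sets with $|S|>m$ contribute $O(C^m\eta^{m+1})$. The others have exactly one link over each edge and no pendant links. In these terms, replace each $E_\ell$ by its finite-rank part. The total error is $O(C^m\eta^{m-1}\theta^{2k})$.

We evaluate the remaining sum exactly. Choosing $S$ amounts to choosing a labeling of $E(\Theta)$ and then, for each edge end, a node with the matching label at that end. Fix the labeling, and let $\alpha$ be its tuple at $v$. Split the sign and the matrix $\Lambda^{k_\gamma+k_{\gamma'}}$ of each link between its two ends. The sum over nodes becomes a network on $\Theta$. Its tensor at $v$ is the part of
$$\prod_{(v,i,\alpha',\chi)}z_{\Gamma_i}\big(\varepsilon_1\Lambda^{k_\gamma}x_1,\dots,\varepsilon_4\Lambda^{k_\gamma}x_4\big)\tag{10}$$
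that is linear in each of $x_1,\dots,x_4$. The product is over the nodes at $v$, and $\gamma$ is the class of the node. We put $\varepsilon_j=(-1)^{\chi_j}$ if $\alpha'_j=\alpha_j$, and $\varepsilon_j=0$ otherwise.

Take the logarithm of (10), modulo monomials of degree at least two in some $x_j$. A term involving exactly the variables $x_j$ with $j\in J\ne\emptyset$ acquires the factor
$$\sum_{\chi\text{ of even weight}}(-1)^{\sum_{j\in J}\chi_j}.$$
This factor is $8$ if $J=\{1,2,3,4\}$ and $0$ otherwise. When $J=\{1,2,3,4\}$, only nodes with $\alpha'=\alpha$ contribute. So the logarithm is
$$8\sum_i\kappa_i(\Lambda^{k_{p(v),i}}x_1,\dots,\Lambda^{k_{p(v),i}}x_4)$$
if $\alpha$ is allowed at $v$, and $0$ otherwise. Its square vanishes in the quotient, so it is also the four-linear part of (10).

Summing over labelings, the main term of (9) is $8^n\,\#Y\cdot W(\mathbf k)$. It is $O(C^m\eta^m)$ in absolute value. Divide (9) by $2^{m-1}Z_{\rm even}/\mathcal N$ and use (8). Since $m=2n$, the lemma follows. ∎

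*Proof of Theorem 3.1.* Let $\mu=2^{n+1}\max_{\mathbf k}|W(\mathbf k)|$. By (7), the error in Lemma 8.2 is at most $(Ck^r)^{m+1}k^{N_3}\vartheta^{2k}\mu$. Take $k$ to be a sufficiently large fixed polynomial in $m$. Then this error is at most $2^{-m-4}\mu$, and $\mu\ge2^{-\operatorname{poly}(m)}$.

There are polynomially many vectors $\mathbf k$, and the graphs have polynomial size. For each $\mathbf k$, use four oracle calls to compute estimates $\hat\delta(Y,\mathbf k)$ and $\hat\delta(Y^0,\mathbf k)$ with additive error at most $2^{-m-4}\mu$. By (8), polynomially many bits suffice.

Choose $\mathbf k$ that maximizes $|\hat\delta(Y^0,\mathbf k)|$. This maximum is at least $\mu/2$. The quantity $W(\mathbf k)$ is the same for $Y$ and $Y^0$, and $1+\#Y\le2^m$. Hence
$$\big|\hat\delta(Y,\mathbf k)-\#Y\cdot\hat\delta(Y^0,\mathbf k)\big|\le(1+\#Y)\,2^{-m-3}\mu\le\mu/8 .$$
So $\#Y$ is the integer nearest to $\hat\delta(Y,\mathbf k)/\hat\delta(Y^0,\mathbf k)$.

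The algorithm stores only finitely many graphs, integers and polynomial bounds. It never computes $\lambda$, $\Lambda$ or the coefficients $c_\gamma$. All its queries are $\mathcal S$-Hamiltonians of bounded degree. ∎

*Proof of Theorem 3.2.* Start from $h=-g$ and repeat the proof with small positive rational couplings. The identity theorem for entire functions replaces Lemma 2.2.

In Lemma 4.1, choose a rational $w<\epsilon/3$. In Lemma 5.1, choose a rational $t\le1/(2q)$. Require each site of a junction to have at most one leg and total coupling at most $2$. The gadgets in Lemma 6.1 meet this requirement for all sufficiently small positive rationals $s_i,s_i'$, which is enough for that proof. The rest of the argument is unchanged.

In units of the original $h$, every site of $G_\tau$ has total coupling at most $3w<\epsilon$. Only finitely many couplings occur, so all are integer multiples of one rational $\beta>0$. The queries are therefore instances of $\operatorname{QPF}(\{g\},\beta)$ of degree at most $\Delta=\lfloor3w/\beta\rfloor$. ∎
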